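\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\z}{\mathfrak z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\vac}{|0\rangle}
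\newcommand{\vev}[1]{\langle #1\rangle}
\newcommand{\tp}{^{\mathsf T}}

\title{\sffamily\bfseries Higher local Hamiltonians, to all orders, for the
non-abelian Thirring and Gross--Neveu models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Wess--Zumino--Witten model of a simply-laced Lie algebra, at
arbitrary positive integer levels, perturbed by the isotropic current-current
interaction. This family contains the $\lambda$-model and the $O(2n)$ and $SU(n)$
Gross--Neveu models. We prove that it is quantum integrable to all orders of
renormalized perturbation theory: each exponent of the affine algebra gives a local
conserved charge in each light-cone direction, and all these charges commute.

The proof starts from the integrals of motion of affine Toda theory. We transport them
to arbitrary level through a two-site affine Gaudin model, and then to the isotropic
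interaction along the renormalization group flow.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many classical integrable field theories in two dimensions are Gaudin models of affine
type \cite{Vic17,DLMV19}. A principal reason to quantize affine Gaudin models is to
establish, from first principles, that these field theories remain integrable after
quantization. One expects a local conserved charge for every exponent of the affine
algebra \cite{FF07,LVY18a}.

Work on this programme has concentrated on \emph{chiral} models, whose observables come
from a vertex algebra. Cubic Hamiltonians were found in \cite{LVY18b}. Quartic ones for
$\widehat{\mathfrak{sl}}_2$ appear in \cite{KLT22}; Franzini and Young \cite{FY22}
proved that they commute, and constructed the whole hierarchy at next-to-leading order.
A full hierarchy for the two-site model of \cite{KL21} at levels $(1,1)$ was recently
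obtained in \cite{ZBLLW26}. Lacroix and Molines \cite{LM26} found the charges of the
$SU(2)$ Wess--Zumino--Witten model up to spin seven.

A chiral model describes a relativistic field theory only at its ultraviolet fixed point.
Away from that point left- and right-movers interact, the coupling runs, and each
conservation law may acquire an anomaly at any order. In this paper we treat this problem
for the interaction
\begin{equation}\label{model}
  \frac{\lambda}{\pi}\int J^a(x)\,\bar J_a(\bar x)\,d^2x ,
\end{equation}
where $J$ and $\bar J$ are currents of a simple Lie algebra $\g$, at levels $k$ and
$\bar k$. This is the non-abelian Thirring model \cite{DF73}, or $\lambda$-model
\cite{Sfe14}, and at level one it includes the Gross--Neveu models \cite{GN74}. The
deformation of the local charges by \eqref{model} is singled out in \cite{LM26} as the
main problem left for future work.

Some of the conservation laws of such theories are known to survive. The counting argument
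of Witten and Goldschmidt--Witten \cite{Wit78,GW80} protects a few currents of low spin,
but becomes inconclusive as the spin grows; see also \cite{EHMM99}. Non-local Yangian
charges were constructed in \cite{Ber91}, and regularized fermionic models are solved by
Bethe ansatz \cite{AL79}. Lowenstein and Speer obtained infinitely many quantum local
currents for the sine-Gordon and abelian massive Thirring models \cite{LS78}, and for the
non-linear sigma model in the $1/N$ expansion \cite{LS79}. For a \emph{relevant}
perturbation of a conformal theory, Zamolodchikov \cite{Zam89} observed that dimensional
analysis generically confines anomalies to first order. The interaction \eqref{model} is
marginal, so that argument does not apply to it. We know of no earlier proof, at fixed
$\g$ and fixed levels, that it has local charges of unbounded spin.

Our main result, Theorem~\ref{main}, is the following. Let $\g$ be of type $A$, $D$ or
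$E$, and let $k,\bar k$ be positive integers. For every positive exponent $s$ of
$\widehat\g$, counted with multiplicity, there are renormalized local fields $W$ and
$\Theta$, of weights $(s+1,0)$ and $(s,1)$, such that
\begin{equation}\label{conservation}
  \bar\partial W=\partial\Theta\qquad\text{to all orders in }\lambda ,
\end{equation}
and $W$ is not a total derivative. The same holds with the two chiralities exchanged,
and all the resulting charges commute. This is a statement about formal power series in
$\lambda$. We do not address convergence, and we do not show that these are the only local
charges.

The only input on integrability is the theorem of Feigin and Frenkel \cite{FF96} on affine
Toda theory. We give the root currents a small anomalous dimension $\eps$. The Toda-like
perturbation by the affine simple roots, of the kind studied in \cite{ABL90}, is then
relevant, and Zamolodchikov's argument applies to it. Its renormalization group
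trajectories are attracted to the isotropic line \eqref{model}. Since the existence of a
conserved current is a Zariski closed condition on the couplings, the charges persist on
that line. The double expansion in $\eps$ and the couplings goes back to \cite{AGG80} for
the sine-Gordon model, and the isotropic limit was used for non-local charges in
\cite{BL91}. To start this argument at level $k>1$ we need chiral integrals of motion at
that level. We obtain them from the monodromy of a Fuchsian equation obeyed by the charges
of a two-site affine Gaudin model.

\begin{center}***\end{center}

The plan is as follows.

In section~\ref{sec:vac} we fix notation, state the Feigin--Frenkel theorem and prove an
algebraic form of Zamolodchikov's argument, which will be used twice.

In section~\ref{sec:pert} we construct the renormalized perturbation series and derive
its Ward identities.

In section~\ref{sec:chiral} we introduce the Gaudin Hamiltonian and pass from level one to
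level $k$.

In section~\ref{sec:all} we study the renormalization group flow and prove the main
theorem. One vertex algebra computation is given in appendix~\ref{app}.

\section{Vacuum modules and chiral integrals of motion}\label{sec:vac}

\subsection{The current algebra}

Let $\g$ be a simply-laced simple Lie algebra of rank $r$ and Coxeter number $h$.
Normalize the invariant form by $(\alpha,\alpha)=2$ for roots $\alpha$, and use it to
identify the Cartan subalgebra $\h$ with $\h^*$. Choose Chevalley root vectors with
$(e_\alpha,e_{-\alpha})=1$. Let $\alpha_1,\dots,\alpha_r$ be the simple roots, $\rho$ the
Weyl vector, $\theta$ the highest root and $\alpha_0=-\theta$. We write
$\ell(\alpha)\in\{1,\dots,h-1\}$ for the height of $\alpha$ modulo $h$. Then
$\ell(-\alpha)=h-\ell(\alpha)$, and $\ell(\alpha)=1$ exactly for
$\alpha=\alpha_0,\dots,\alpha_r$. The Casimir tensor is
\[
 \Omega=\Omega_\h+\sum_\alpha X_\alpha,\qquad X_\alpha=e_\alpha\otimes e_{-\alpha},
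 \qquad \Omega_\h\in\h\otimes\h .
\]
Recall that $\sum_\alpha\alpha\otimes\alpha=2h\Omega_\h$.

For $s\ge1$ let $m_s$ be the number of exponents of $\g$ congruent to $s$ modulo $h$.
This is the multiplicity of $s$ as an exponent of $\widehat\g$. It is zero if $h$ divides $s$.

For a positive integer $k$, let $V=L_k$ be the simple vacuum module of $\widehat\g$ at
level $k$. It is a unitary vertex algebra, defined over $\QQ$, with translation operator
$\partial$. We write $V_p^\mu$ for the subspace of conformal weight $p$ and $\h$-weight
$\mu$, omitting an index when it is summed over. Thus $V_0=\CC\vac=\ker\partial$ and
$V_1=\g$. The $0$th product makes $V/\partial V$ a Lie algebra.

\subsection{Integrals of motion}

Under the Heisenberg algebra of $\h$ we have $V^\mu=\pi_\mu\otimes Z^\mu$, where $\pi_\mu$
is the Fock module of momentum $\mu$ and $Z^\mu$ is the space of highest vectors. Let
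$b\neq0$ lie in a field $K$ of characteristic zero. Rescaling the momentum gives a
$V^0$-module $V^\mu[b]=\pi_{b\mu}\otimes Z^\mu$ over $K$, which we identify with $V^\mu$ as
a vector space. It has its own translation operator, again written $\partial$, and its own
conformal weight
\begin{equation}\label{kappa}
 L_0=p+\tfrac12\kappa\,(\mu,\mu)\quad\text{on }V^\mu_p[b],\qquad \kappa=(b^2-1)/k .
\end{equation}
For $\mu\ne0$ the operator $\partial$ is injective, since it equals $(b/k)\mu_{-1}$ plus
terms which do not raise the number of oscillators.

The space of \emph{chiral integrals of motion} of spin $s\geq1$ is
\begin{equation}
 \cI_s(k,b)=\bigl\{W\in V^0_{s+1}/\partial V^0_s\ :\
 W_{(0)}e_{\alpha_i}\in\partial V^{\alpha_i}[b]\ \text{ for } i=0,\dots,r\bigr\},
\end{equation}
where $W_{(0)}$ acts in the module $V^{\alpha_i}[b]$. The sum
$\cI(k,b)=\bigoplus_{s\ge1}\cI_s(k,b)$ is a graded Lie algebra. Replacing all $\alpha_i$ by
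$-\alpha_i$ gives an isomorphic one, by the Chevalley involution. The defining equations
have coefficients in $\QQ[b]$. Hence, for $b$ transcendental over $\QQ$, this Lie algebra
is obtained by extension of scalars from a single one over $\QQ(b)$.

For $k=1$ we have $V^\mu[b]=\pi_{b\mu}$, and $\cI(1,b)$ is the space of local integrals of
motion of quantum affine Toda theory.

\begin{theorem}[Feigin--Frenkel {\cite[\S4.7]{FF96}}]\label{FF}
For generic, and hence for transcendental, $b$, the Lie algebra $\cI(1,b)$ is abelian and
$\dim\cI_s(1,b)=m_s$.
\end{theorem}

\subsection{Lifting integrals of motion}\label{sec:lift}

Take two vacuum modules $V=L_k$ and $V'=L_{k'}$, with parameters $b,b'\in K^\times$ and
corresponding $\kappa,\kappa'$. On
$\cW=\bigoplus_\mu V^\mu[b]\otimes V'^{-\mu}[b']$ we have commuting translations
$\partial,\partial'$, and so a Koszul complex
\[
 \cK:\quad \cW\longrightarrow\cW\,dx\oplus\cW\,dx'\longrightarrow\cW\,dx\,dx',\qquad
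 d_0=dx\,\partial+dx'\,\partial' .
\]
It is a sum of finite-dimensional complexes $\cK^{p,q}$, where $V_p\otimes V'_q$, $dx$ and
$dx'$ have bidegrees $(p,q)$, $(-1,0)$ and $(0,-1)$. By the K\"unneth formula,
$H^0(\cK^{p,q})=0$ unless $p=q=0$, and for $s\geq1$
\begin{equation}\label{kunneth}
\begin{gathered}
 H^1(\cK^{s,0})=(V^0_{s+1}/\partial V^0_s)\,dx,\qquad
 H^1(\cK^{0,s})=(V'^0_{s+1}/\partial'V'^0_s)\,dx',\\
 H^1(\cK^{p,q})=0\quad\text{if }pq\ne0 .
\end{gathered}
\end{equation}
Let $N$ be the operator $L_0$ of the first factor minus the degree in $dx$. Define $N'$
in the same way for the second factor.

Let $C_0$ be a finite sum of complexes $\cK^{p,q}$ with $(p,q)\neq(0,0)$, and let
$d=d_0+td_1+\cdots$ be a differential on $C=C_0[[t]]$. The long exact sequence for
multiplication by $t$ shows that $H^1(C)$ is free over $K[[t]]$, and that
$H^1(C)/tH^1(C)$ embeds in $H^1(C_0)$. We say that the classes in the image \emph{lift}.

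\begin{lemma}\label{lift}
Suppose that $\kappa'\notin\QQ$, that $C_0$ contains $\cK^{s,0}$, and that
\begin{itemize}
\item[(a)] $d$ commutes with $\nabla=-\kappa't\partial_t+N'+tM$, for some
$K[[t]]$-linear $M$ preserving form degree;
\item[(b)] there is $c\in K^\times$ such that, for all $W\in V^0_{s+1}$,
\[
 d_1(W\,dx)\equiv c\sum_{i=0}^r(W_{(0)}e_{\alpha_i})\otimes e_{-\alpha_i}\,dx\,dx'
 \pmod{\operatorname{im}d_0}.
\]
\end{itemize}
Then the class of $W\,dx$ lifts if and only if $W\in\cI_s(k,b)$.
\end{lemma}

\begin{proof}
We have $H^2(\cK)=\bigoplus_\mu(V^\mu[b]/\partial)\otimes(V'^{-\mu}[b']/\partial')$, and
$e_{-\alpha_i}$ is not a translate. So $d_1(W\,dx)$ is $d_0$-exact if and only if
$W\in\cI_s(k,b)$. This proves necessity. It also shows that for $W\in\cI_s(k,b)$ there is
$w=W\,dx+tw_1$ with $dw\in t^2C$.

Let $\Pi$ be the projector onto the generalized kernel of $\nabla$, defined on each
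finite-dimensional space $C/t^nC$ and hence on $C$. It commutes with $d$ and preserves each
$t^nC$. Since $N'(W\,dx)=0$, we have $\Pi w\equiv W\,dx$ modulo $t$.

Suppose that $d\Pi w=\Pi\,dw$ is nonzero, with leading term $t^nu$. Then $n\ge2$, and $u$ is
a generalized eigenvector of $N'$ with eigenvalue $n\kappa'$. The eigenvalues of $N'$ on
two-forms are $q-1+\frac12\kappa'(\mu,\mu)$, where $V'^{-\mu}_q\neq0$. As $\kappa'$ is
irrational, we get $q=1$ and $n=\frac12(\mu,\mu)$. But $V'_1=\g$, so $\mu$ is a root or zero
and $n\le1$. This contradiction shows that $\Pi w$ is closed.
\end{proof}

\section{Construction of the perturbed theory}\label{sec:pert}

We use Epstein--Glaser renormalization \cite{EG73}, in the Euclidean form developed by
Nikolov, Stora and Todorov \cite{Nik09,NST14}. The methods of this section are standard.
We give the arguments because we need them uniformly in a parameter $\eps$.

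\subsection{The algebra of local fields}\label{sec:fields}

Let $V=L_k$ and $\bar V=L_{\bar k}$ be the left- and right-moving current algebras. Put
$b=\sqrt{1+k\eps}$ and $\bar b=\sqrt{1+\bar k\eps}$ in $\CC[[\eps]]$, so that both
parameters $\kappa$ equal $\eps$. Our space of local fields is
\[
 \cH=\bigoplus_{p,q}\cH^{p,q},\qquad
 \cH^{p,q}=\bigoplus_\mu V_p^\mu[b]\otimes\bar V_q^{-\mu}[\bar b] .
\]
It carries translations $\partial,\bar\partial$ and the scaling dimension
$L=p+q+\eps(\mu,\mu)$.

For $A_i\in\cH$ let $\vev{A_1(x_1)\cdots A_n(x_n)}$ be the product of the fields applied
to the vacuum. It takes values in $\prod_{p,q}\cH^{p,q}$, so it records correlators with
arbitrary fields inserted far away. At $\eps=0$ it is the usual product of holomorphic and
antiholomorphic vertex operators. That product factorizes into a free-boson part and a part
acting on the spaces $Z^\mu$. For general $\eps$ we define it by rescaling the momenta in
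the free-boson part by $b$ and $\bar b$. This is the usual deformation of a conformal theory
by abelian currents; see \cite{Mor23}. It changes the coefficients of the Wick contractions,
and introduces the single-valued symmetric factor
\[
 \prod_{i<j}|x_{ij}|^{2\eps(\mu_i,\mu_j)},\qquad x_{ij}=x_i-x_j .
\]
Free bosons have an operator product expansion for all momenta. So the deformed products
are symmetric, obey the operator product expansion, and are covariant under translations,
rotations and the dilatations generated by $L$. The derivatives $\partial_{x_i}$ and
$\bar\partial_{x_i}$ act as $\partial$ and $\bar\partial$ on $A_i$.

For a finite set $I$, let $\cF_I$ be the algebra of functions of distinct points
$(x_i)_{i\in I}$ generated by $x_i$, $\bar x_i$, $x_{ij}^{-1}$, $\bar x_{ij}^{-1}$ and
$\log|x_{ij}|$. At each order in $\eps$, the components of our products lie in $\cF_I$.

\subsection{Renormalization}

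A function or distribution has \emph{bidegree} $(p,q)$ if it has weight $p-q$ under rotations
and is a generalized eigenvector, with eigenvalue $p+q$, of the Euler operator
$E=\sum_iE_i$. Here $E_i=x_i\partial_{x_i}+\bar x_i\bar\partial_{x_i}$.

A \emph{renormalization scheme} is a family of linear maps $R_I$ from $\cF_I$ to
distributions on $\CC^I$ with the following properties. Each $R_If$ extends $f$. The maps
preserve bidegree, and commute with relabelling, with simultaneous translations and with
multiplication by polynomials. Finally, if $I=J\sqcup J'$, then
\begin{equation}\label{factor}
 R_I(f f'a)=(R_Jf)(R_{J'}f')\,a
 \quad\text{on }U_{J,J'}=\{x_j\ne x_{j'}\text{ for }j\in J,\ j'\in J'\}.
\end{equation}
Here $f\in\cF_J$, $f'\in\cF_{J'}$, and $a$ is a product of generators linking $J$ to $J'$.

Schemes exist, by induction on $|I|$. Indeed, \eqref{factor} defines $R_If$ consistently
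off the total diagonal. After removing the centre of mass, it remains to extend distributions
with a bidegree across the origin. This is always possible \cite[\S4]{NST14}, and the ambiguity
lies in the span of the derivatives of the delta function. That span is an injective bigraded
module over the polynomial ring, so the extension can be chosen linear over polynomials. One
then averages over permutations.

We fix any scheme from now on. Let $Y$ be either $E$, or one of
$\partial_{x_0},\bar\partial_{x_0}$ for a marked index $0$. For $J\subset I$ use a base point
$x_J$ and relative coordinates $y$ on $\CC^J$. We take $x_J=x_0$ if $Y$ is a derivative and
$0\in J$, and the centre of mass otherwise. Let $I/J$ be $I$ with $J$ collapsed to the point
$x_J$.

\begin{lemma}\label{contact}
There are maps $c_J$, for $|J|\ge2$, from translation-invariant elements of $\cF_J$ to finite
combinations of derivatives of $\delta(y)$, such that
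\begin{equation}\label{contacteq}
 YR_I-R_IY=\sum_{J\subset I}R_{I/J}\circ c_J .
\end{equation}
They are linear over polynomials in $y,\bar y$ and have the same bidegree as $Y$. If $Y$ is a
derivative, then $c_J=0$ unless $0\in J$.
\end{lemma}

To apply $c_J$ to an element of $\cF_I$, one Taylor expands in $y,\bar y$ all factors which
are smooth at $y=0$. The coefficients lie in $\cF_{I/J}$, and $R_{I/J}$ acts on them.

\begin{proof}
Call the left-hand side $a_I$. It commutes with translations and with polynomials, and it
vanishes if $|I|=1$ or if $Y$ does not involve the points of $I$. By \eqref{factor}, on
$U_{J,J'}$ we have
\[
 a_I(ff'a)=\bigl((a_Jf)(R_{J'}f')+(R_Jf)(a_{J'}f')\bigr)a .
\]
Define $c_I$ inductively by \eqref{contacteq}. On $U_{J,J'}$, the only proper subsets of $I$
which contribute to the sum lie inside $J$ or inside $J'$. By induction and \eqref{factor},
they add up to the expression just displayed. Hence $c_I$ is supported on the total diagonal.
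The other properties follow by the same induction.
\end{proof}

When \eqref{contacteq} is applied to a product of fields, the expansion in $y$ is the operator
product expansion. So $c_J$ replaces the fields in $J$ by a finite sum of local fields at $x_J$,
multiplied by derivatives of $\delta(y)$. We call these \emph{contact terms}. They do not
depend on the fields outside $J$.

\subsection{Ward identities}\label{sec:ward}

The space of marginal couplings is
$\cH^{1,1}=(\h\otimes\h)\oplus\bigoplus_\alpha\CC X_\alpha$. We write $g$ for its general
element, $g_\perp$ for the part of $g$ along the $X_\alpha$, and $\cO=\CC[[\eps,g]]$.

Let $F$ be a smooth, compactly supported, $\cH$-valued function which equals the constant
$g$ on the unit disc. The interacting correlators are the formal series
\[
 \vev{A_1(x_1)\cdots A_m(x_m)}_F=\sum_{n\geq0}\frac1{n!}\int
 R\vev{A_1(x_1)\cdots A_m(x_m)F(y_1)\cdots F(y_n)}\prod_{j=1}^n\frac{d^2y_j}{\pi}.
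\]
Here $R$ acts on the product of fields, and the coefficients of $F$ serve as test functions.
We keep the points $x_i$ in the unit disc, and allow the $A_i$ to have coefficients in $\cO$.
The map $A\mapsto\vev{A(x)}_F$ is injective, because this is so at $F=0$.

Define a commutative product on $\g\otimes\g$ by
$(a\otimes\bar a)*(c\otimes\bar c)=[a,c]\otimes[\bar a,\bar c]$.

\begin{proposition}\label{ward}
\begin{itemize}
\item[(i)] There are commuting $\cO$-linear operators $P=\partial+O(g)$ and
$\bar P=\bar\partial+O(g)$ on local fields, of bidegrees $(1,0)$ and $(0,1)$, such that at
separated points
\[
 \partial_x\vev{A(x)\cdots}_F=\vev{(PA)(x)\cdots}_F,\qquad
 \bar\partial_x\vev{A(x)\cdots}_F=\vev{(\bar PA)(x)\cdots}_F .
\]
For $W\in V^0$, the term of $\bar PW$ linear in $g$ is $(W_{(0)}\otimes1)g$ modulo
$\partial\cH$.
\item[(ii)] There is a formal vector field $\beta$ on the space of couplings $(\eps,g)$, with
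\begin{equation}\label{beta}
 \beta(\eps)=0,\qquad \beta(g)=2\eps g_\perp-g*g+O(\eps g^2,g^3),
\end{equation}
and an $\cO$-linear operator $\gamma=O(g)$ preserving bidegree, such that
$\nabla=L-\gamma-\beta$ satisfies $[\nabla,P]=P$ and $[\nabla,\bar P]=\bar P$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Apply Lemma~\ref{contact} with $x_0=x$. At separated points, $J$ consists of $x$ and some
of the $y_j$. Since $F$ is constant near $x$, only the undifferentiated delta functions survive
the integration. Their coefficients define $P-\partial$ and $\bar P-\bar\partial$, and the
bidegrees follow from that of $c_J$. The two operators commute, by injectivity.

At first order, we have
$W(x)g(y)=\sum_n(x-y)^{-n-1}((W_{(n)}\otimes1)g)(y)$. For $n\ge0$ the function $(x-y)^{-n-1}$
has a unique extension of its bidegree, whose $\bar\partial_x$-derivative is
$\pi\partial_y^n\delta(x-y)/n!$. The linear term of $\bar PW$ is therefore
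$\sum_{n\ge0}(-\partial)^n(W_{(n)}\otimes1)g/n!$.

(ii) Before renormalization, applying $L$ to the value of a product is the same as applying $E$,
plus $L$ on each field. After renormalization we must subtract the contact terms of
Lemma~\ref{contact} for $Y=E$.

The terms which involve only copies of $F$ amount, after integration by parts, to a variation
\[
 \dot F=(L-2-E)F-(\text{local terms of order at least two in }F).
\]
On the unit disc $\dot F$ is constant, and by bidegree it lies in $\cH^{1,1}$. This constant
defines $\beta(g)$. Its linear term is $(L-2)g=2\eps g_\perp$. At $\eps=0$, the marginal part
of $g(y)g(0)$ is $g*g/|y|^2$, and $(E+2)R|y|^{-2}=2\pi\delta(y)$. This gives \eqref{beta}.

The contact terms which involve one $A_i$ are derivatives of correlators of local fields at
$x_i$. By (i), they are insertions of a field $\gamma A_i$. Let $\cD$ be $L$, acting on the
value of a correlator, minus the derivative along $\dot F$. At separated points we obtain the
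Callan--Symanzik equation
\begin{equation}\label{CS}
 \cD\vev{A_1(x_1)\cdots A_m(x_m)}_F
 =\sum_i\vev{\cdots\bigl((E_i+\nabla)A_i\bigr)(x_i)\cdots}_F .
\end{equation}
The operator $\cD$ commutes with $\partial_{x_i}$ and $\bar\partial_{x_i}$. Differentiating
\eqref{CS} for $m=1$ gives the commutation relations.
\end{proof}

At $\eps=0$ the same construction applies to all of $V\otimes\bar V$, with couplings in
$\g\otimes\g$, and it restricts to the one above. It is then $\g\oplus\g$-equivariant, because
$R$ acts only on scalar functions. In particular $\beta$ is tangent to the \emph{isotropic line}
\[
 \eps=0,\qquad g=\lambda\Omega,
\]
on which our theory is exactly the model \eqref{model}.

\subsection{Conserved currents and their charges}\label{sec:charges}

The differential $d=dx\,P+d\bar x\,\bar P$ deforms the Koszul complex $\cK$ of $\cH$. A one-form
$j=W\,dx+\Theta\,d\bar x$ is closed exactly when $\bar PW=P\Theta$. This is the conservation law
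\eqref{conservation}, valid inside all correlators at separated points. A \emph{conserved charge}
is a class in $H^1$ of the deformed complex. It has spin $s$ if it has bidegree $(s,0)$, and spin
$-s$ if it has bidegree $(0,s)$. We extend $\nabla$ to forms by subtracting the form degree. It then
commutes with $d$.

Let $\chi$ be a test function in the unit disc, equal to $1$ near $x'$. For any one-form $j$ and
field $A$, the expression
\[
 \int\frac{d^2x}{\pi}\,\chi(x)\Bigl(\bar\partial_x\vev{W(x)A(x')}_F
 -\partial_x\vev{\Theta(x)A(x')}_F-\vev{(\bar PW-P\Theta)(x)A(x')}_F\Bigr)
\]
consists of the contact terms which contain both $x$ and $x'$. By Proposition~\ref{ward}(i), it
equals $\vev{(Q_jA)(x')}_F$ for a unique local field $Q_jA$. This field is $\cO$-bilinear in $j$
and $A$, and its bidegree is the sum of theirs.

If $j$ is closed, the expression is the contour integral
$\frac1{2\pi i}\oint\vev{j\,A(x')}_F$ around $x'$, smeared by $d\chi$. It follows that $Q_j$
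commutes with $P$ and $\bar P$, and that $Q_j=0$ if $j$ is exact. Moreover \eqref{CS} gives
\begin{equation}\label{leibniz}
 \nabla(Q_jA)=Q_{\nabla j}A+Q_j\nabla A ,
\end{equation}
because the Lie derivative of a closed form along the Euler field is exact on the support of
$d\chi$. We obtain a bracket $[j,j']=Q_jj'$ on conserved charges, of which $\nabla$ is a derivation.
It is the usual commutator of charges, and at $g=0$ it reduces to
$[W\,dx,W'\,dx]=(W_{(0)}W')\,dx$.

All these identities survive the substitution of formal series for the couplings. For those which
involve $\nabla$, the substitution must intertwine $\beta$ with a derivation of the new coefficient
ring.

\section{Chiral Hamiltonians at level $k$}\label{sec:chiral}

\subsection{Gaudin Hamiltonian}

In this section $V=L_k$ and $V'=L_1$ are both left-moving. We work in the vertex algebra
$\cW=\bigoplus_\mu V^\mu\otimes V'^{-\mu}$, with conformal vector $\omega$, translation operator
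$T$ and weight spaces $\cW_n$.

Let $\phi^1$ and $\phi^2$ be the Cartan currents of $V$ and $V'$, rescaled to level one. For a
symmetric $2\times2$ matrix $M$, put
$\omega_M=\frac12\sum_{i,j}M_{ij}(\phi^i_{-1},\phi^j_{-1})\vac$. Let $\omega_{\rm pf}$ be the
Sugawara vector of $V$ minus its Heisenberg part, so that $\omega=\omega_{\rm pf}+\omega_{\mathbf 1}$.
The sector $\mu$ has momentum $\mu\otimes\mathsf p$, where $\mathsf p=(k^{-1/2},-1)\tp$.

Fix a transcendental number $\nu$, and let $\nu'=k-1-\nu$. As we check in appendix~\ref{app},
there are $u,v\in\CC^2$ with $u\cdot u=v\cdot v=1$ and
\begin{equation}\label{uv}
 (u\cdot\mathsf p)^2=\frac1k-\frac1\nu,\qquad (v\cdot\mathsf p)^2=\frac1k-\frac1{\nu'},\qquad
 \nu\,uu\tp+\nu'vv\tp=k(\mathbf 1-\mathsf p\mathsf p\tp).
\end{equation}
Define
\begin{equation}
 S(t)=\nu\,(\omega_{\rm pf}+\omega_{uu\tp})+\sum_\alpha t^{\ell(\alpha)}X_\alpha
      +\nu't^h(\omega_{\rm pf}+\omega_{vv\tp})\ \in\ \cW_2 .
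\end{equation}
This is a quadratic Hamiltonian density of trigonometric Gaudin type, with two sites whose
positions have ratio $t^h$. We need only the following two properties. The first deforms the
Virasoro master equation of \cite{HK89}.

\begin{proposition}\label{riccati}
With $\mathsf a=k(h+1)t^h$ and $\mathsf b=\nu+(\nu'-h)t^h$, we have
\begin{equation}\label{riccatieq}
 \tfrac12S_{(1)}S=\mathsf a\,\omega+\mathsf b\,S-(1-t^h)\,t\partial_tS .
\end{equation}
Moreover $S(1)=k\omega_d-(h+1)\omega_c$, where $\omega_d$ is the Sugawara vector of the diagonal
currents and $\omega_c=\omega-\omega_d$.
\end{proposition}

The proof is a direct computation, given in appendix~\ref{app}.

\subsection{A Fuchsian equation for the charges}

Put $D=S_{(0)}$ and $\nabla_S=S_{(1)}+(1-t^h)t\partial_t$. Skew-symmetry gives
$S_{(0)}S=\frac12T(S_{(1)}S)$, and hence $[S_{(1)},S_{(0)}]=\frac12(S_{(1)}S)_{(0)}$. By
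\eqref{riccatieq},
\[
 [T,D]=0,\qquad[\nabla_S,T]=D,\qquad[\nabla_S,D]=\mathsf aT+\mathsf bD .
\]
So $\nabla_S$ acts on the Koszul complex of $T$ and $D$. Explicitly, for $s\ge1$ this is the complex
of $\CC[t]$-modules
\begin{equation}\label{TD}
 \cW_s[t]\xrightarrow{\ w\,\mapsto\,(Tw,Dw)\ }\cW_{s+1}[t]^{\oplus2}
 \xrightarrow{\ (w,w')\,\mapsto\,Dw-Tw'\ }\cW_{s+2}[t].
\end{equation}
The action is by $\nabla_S$ on the first term, by $\nabla_S-\mathsf b$ on the last, and by
\[
 (w,w')\mapsto(\nabla_Sw-w',\ \nabla_Sw'-\mathsf aw-\mathsf bw')
\]
in the middle.

Since $T$ is injective in positive weight, $H^1$ of \eqref{TD} is the kernel of $D$ on
$(\cW_{s+1}/T\cW_s)[t]$. It is thus a vector bundle on the $t$-line, whose sections are the charges
of spin $s$ commuting with the Gaudin Hamiltonian. Each fibre embeds in $H^1$ of the specialized
complex. The horizontal sections are the solutions of
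\begin{equation}\label{fuchs}
 (1-t^h)\,t\partial_tw+S_{(1)}w-T^{-1}Dw\equiv0\pmod{T\cW_s}.
\end{equation}
This equation has first-order poles at $t=0$ and at the $h$th roots of unity. It keeps its form
under $t\mapsto1/t$ and $S\mapsto t^{-h}S$, which exchanges $(\nu,u,\alpha)$ with
$(\nu',v,-\alpha)$. So $t=\infty$ is a singular point of the same kind as $t=0$.

The zero mode of the left-hand side of \eqref{fuchs} is $[\nabla_S,w_{(0)}]$, computed in the Lie
algebra of formal modes. A state of positive weight has vanishing formal zero mode only if it is a
translate. Therefore the bracket of two solutions is a solution.

\subsection{From level one to level $k$}

Let $\z_s(k,b)$ be the spin $s$ part of the centre of $\cI(k,b)$.

\begin{theorem}\label{levelk}
For all $k,s\ge1$ and transcendental $b$, we have $\dim\z_s(k,b)\ge m_s$.
\end{theorem}

\begin{proof}
It is enough to treat one transcendental complex value of $b$. Let $\cS_s$ be the space of solutions
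of \eqref{fuchs} in the sector $0<\arg t<2\pi/h$, and let $\cS=\bigoplus_{s\geq1}\cS_s$.

\emph{The point $t=0$.} Rotate $(\phi^1,\phi^2)$ to the orthonormal basis $(u,u^\perp)$. By
\eqref{uv}, this identifies $\cW$ with $\bigoplus_\mu V^\mu[b]\otimes V'^{-\mu}[b']$, where
\[
 b^2=1-k/\nu,\qquad b'^2=1+1/\nu,\qquad \kappa=-1/\nu,\qquad\kappa'=1/\nu .
\]
At $t=0$ we have $T=\partial+\partial'$ and $D=\nu\partial$. So \eqref{TD} reduces to
$\bigoplus_{p+q=s}\cK^{p,q}$, on which $N+N'=s$, and
\[
 (1-t^h)^{-1}\nabla_S=t\partial_t+\nu N+O(t)=t\partial_t+\nu s-\nu N'+O(t).
\]
After an affine change, this is hypothesis (a) of Lemma~\ref{lift}, for either ordering of the two
factors. The coefficient of $t$ in $S$ is $\sum_iX_{\alpha_i}$, and
$X_{(0)}W\equiv-W_{(0)}X$ modulo $T\cW$. This gives hypothesis (b), with $\alpha_i$ replaced by
$-\alpha_i$ for the second factor.

The classes which lift form an $N$-stable subspace of \eqref{kunneth}. By the lemma, the fibre of our
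bundle at $t=0$ is therefore $\cI_s(k,b)\oplus\cI_s(1,b')$. The local exponents on these summands are
$-\nu s$ and $0$. They do not differ by an integer, so the Frobenius method gives
\[
 \cS_s=\cS'_s\oplus\cS^0_s,\qquad \cS'_s\cong\cI_s(k,b),\qquad\cS_s^0\cong\cI_s(1,b').
\]
Solutions in $\cS^0_s$ are holomorphic on $|t|<1$, those in $\cS'_s$ are $t^{-\nu s}$ times
holomorphic, and the isomorphisms take leading coefficients.

Exponents add under the bracket. Hence $\cS'$ and $\cS^0$ are subalgebras, and the isomorphisms
respect brackets. Also $[\cS'_s,\cS^0_{s'}]=0$, because $-\nu s$ is congruent modulo $\ZZ$ to neither
$0$ nor $-\nu(s+s')$. By Theorem~\ref{FF}, $\cS^0$ is central in $\cS$, and
$\cS/\cS^0\cong\cI(k,b)$.

\emph{The point $t=\infty$.} In the same way, the solutions holomorphic at infinity form a central
subspace $\cS^\infty$, with $\dim\cS^\infty_s=m_s$. It remains to show that
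$\cS^0_s\cap\cS_s^\infty=0$ whenever $h$ does not divide $s$.

\emph{The roots of unity.} Let $\zeta=e^{2\pi i/h}$, and let $\sigma$ be the automorphism of $\cW$
acting on the sector $\mu$ by $\zeta^{(\rho,\mu)}$. Then $S(\zeta t)=\sigma S(t)$. A solution
holomorphic at $0$ is determined by its value there, and that value is fixed by $\sigma$. So it obeys
$w(\zeta t)=\sigma w(t)$ for $|t|<1$. The same holds at infinity. If
$w\in\cS_s^0\cap\cS_s^\infty$, this rule therefore extends $w$ to a single-valued holomorphic function
on the Riemann sphere minus the $h$th roots of unity. If $w\ne0$, its order at $t=1$ is an integer,
and is a local exponent of \eqref{fuchs}.

At $t=1$ we have $T=\partial_d+\partial_c$ and $D=k\partial_d-(h+1)\partial_c$, where
$\partial_d,\partial_c$ are the translations of the commuting Virasoro vectors $\omega_d,\omega_c$.
Both act unitarily. So $\cW$ is a sum of tensor products of lowest weight $\mathfrak{sl}_2$-modules,
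and the kernel of each translation is the subspace where the corresponding weight is zero. By the
K\"unneth formula, $H^1$ is spanned by states whose weights for $(\omega_d,\omega_c)$ are $(s+1,0)$ or
$(0,s+1)$. On these, $S_{(1)}-T^{-1}D$ acts by $ks$ and by $-(h+1)s$. The only possible exponents at
$t=1$ are thus
\[
 \frac{ks}{h}\qquad\text{and}\qquad-s-\frac sh .
\]
The second is not an integer and the first is positive. Hence $w$ vanishes at $t=1$, and by symmetry at
every $h$th root of unity. It is then a holomorphic map from the sphere to $\cW_{s+1}/T\cW_s$ with a
zero, so $w=0$.
\end{proof}

\section{Higher local Hamiltonians to all orders}\label{sec:all}

We return to the non-chiral theory of section~\ref{sec:pert}.

\subsection{The anisotropic trajectory}

\begin{proposition}\label{traj}
There is a unique series $G=t\sum_iX_{\alpha_i}+O(t^2)$, with coefficients in $\CC[[\eps,t]]$, such
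that the substitution $g=\eps G$ intertwines $\beta$ with $2\eps\,t\partial_t$. Its value at $\eps=0$ is
\begin{equation}\label{rmatrix}
 G(0,t)=\frac{1}{1-t^h}\Bigl(t^h\Omega_\h+\sum_\alpha t^{\ell(\alpha)}X_\alpha\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{beta}, the condition reads $t\partial_tG=G_\perp-\frac12G*G+O(\eps G^2)$. It determines the
coefficient of $t^n$ recursively, since $G\mapsto nG-G_\perp$ is invertible for $n\ge2$.

We check that \eqref{rmatrix} solves it at $\eps=0$. We have $\Omega_\h*X_\alpha=-2X_\alpha$ and
$X_\alpha*X_{-\alpha}=-\alpha\otimes\alpha$. Also $X_\alpha*X_{\alpha'}=-X_{\alpha+\alpha'}$ if
$\alpha+\alpha'$ is a root, and the remaining products vanish. Put $z=t^h$. The coefficient of
$\Omega_\h$ is $hz/(1-z)^2$ on both sides. By the root count \eqref{count}, the coefficients of
$t^\ell X_\alpha/(1-z)$, with $\ell=\ell(\alpha)$, are
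\[
 \ell+\frac{hz}{1-z}\qquad\text{and}\qquad 1+\frac{2z+(\ell-1)+(h-1-\ell)z}{1-z},
\]
and these are equal.
\end{proof}

Let $K=\CC((\eps))$, and let $\varphi:\cO\to K[[t]]$ be the substitution $g=\eps G$.

\begin{proposition}\label{aniso}
After the substitution $\varphi$ there are, for each $s\ge1$, $m_s$ conserved charges of spin $s$
which are linearly independent over $K[[t]]$. All of them commute.
\end{proposition}

\begin{proof}
On $\cK^{s,0}$ we have $N-N'=s$, so
$\frac12(\nabla-s)=-\eps\,t\partial_t+N'+O(t)$. This is hypothesis (a) of Lemma~\ref{lift}, with
$\kappa'=\eps$. Hypothesis (b) is the first-order formula in Proposition~\ref{ward}(i). So the conserved
charges of spin $s$ form a free $K[[t]]$-module with fibre $\cI_s(k,b)$, where $b=\sqrt{1+k\eps}$ is
transcendental over $\QQ$.

On this module $\nabla-s=-2\eps\,t\partial_t+O(t)$. Hence each $W\in\cI_s(k,b)$ has a unique lift $j_W$
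with $\nabla j_W=sj_W$. By \eqref{leibniz} and uniqueness, $[j_W,j_{W'}]=j_{[W,W']}$. Now take $W$ in
$\z_s(k,b)$ and apply Theorem~\ref{levelk}.
\end{proof}

\subsection{Attraction to the isotropic line}

As $t\to1$, the coupling \eqref{rmatrix} becomes large and parallel to $\Omega$. We cannot set $t=1$ in a
formal series, and the following lemma takes the place of that limit. The \emph{initial form} of a series
is its homogeneous part of lowest degree.

\begin{lemma}\label{attract}
Let $\xi=\xi_2+\xi_3+\cdots$ be a formal vector field on $\CC^n$, where $\xi_i$ has coefficients of degree
$i$. Suppose that $\xi$ is tangent to a line $\CC e$, that $\xi_2(e)=e$, and that the derivative of $\xi_2$
at $e$ has real eigenvalues at most $1$ on $\CC^n/\CC e$. Let $I$ be a $\xi$-stable ideal of formal series,
all of whose initial forms vanish at $e$. Then $I$ vanishes on $\CC e$.
\end{lemma}

\begin{proof}
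Choose linear coordinates $(x,y)$ with $e=(1,0)$, and blow up the origin by setting $y=x\eta$. Let
$\tilde I\subset\CC[[x,\eta]]$ be generated by the series $x^{-\operatorname{ord}f}f(x,x\eta)$, for
$0\neq f\in I$. By hypothesis it is a proper ideal. The quotient $\CC[[x,\eta]]/\tilde I$ is a completed
local ring of the blow-up of the scheme defined by $I$, and $x$ is an equation of the exceptional divisor.
So $x$ is not a zero divisor in this nonzero ring, and no power of $x$ lies in $\tilde I$.

The vector field $\tilde\xi=x^{-1}\xi$ is regular in $(x,\eta)$. It preserves the ideals $(x)$ and $(\eta)$.
It also preserves $\tilde I$, because $\operatorname{ord}\xi f>\operatorname{ord}f$. Its linear part has
eigenvalue $1$ on $x$, and real eigenvalues at most $0$ on the $\eta_i$. The semisimple part of
$\tilde\xi$, defined modulo each power of the maximal ideal, is a derivation which preserves all three
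ideals. We can therefore choose coordinates $x',\eta'$ which generate $(x)$ and $(\eta)$ and which are
eigenfunctions of it. The weight of $x'$ is $1$, and the weights of the $\eta'_i$ are at most $0$.

Suppose that $I$ does not vanish on the line. Then some element of $\tilde I$ contains a monomial $x'^m$.
Its component of weight $m$ also lies in $\tilde I$. Every monomial of weight $m$ is divisible by $x'^m$, so
this component is $x'^m$ times a unit. Thus $x^m\in\tilde I$, a contradiction.
\end{proof}

\begin{proposition}\label{closure}
Every element of $\ker\varphi$ vanishes on the isotropic line. On that line,
$\beta=(2h\lambda^2+O(\lambda^3))\,\partial_\lambda$.
\end{proposition}

\begin{proof}
We apply the lemma to $\xi=\beta/2h$, $e=(0,\Omega)$ and $I=\ker\varphi$. The ideal is stable by
Proposition~\ref{traj}. If $f\in I$ has initial form $f_n$, the coefficient of $\eps^n$ in $\varphi(f)$ is
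$f_n(1,G(0,t))$. Hence the polynomial
\[
 f_n\Bigl(1-t^h,\ t^h\Omega_\h+\sum_\alpha t^{\ell(\alpha)}X_\alpha\Bigr)
\]
vanishes identically. Setting $t=1$ gives $f_n(e)=0$.

On an irreducible component of $\g\otimes\g$ with highest weight $\mu$, the operator
$g\mapsto-2\Omega*g$ acts by $4h-(\mu,\mu+2\rho)$. The trivial component is $\CC\Omega$, so
$-\Omega*\Omega=2h\Omega$. This gives $\xi_2(e)=e$ and the formula for $\beta$. The eigenvalues transverse
to the line are $0$, for the coordinate $\eps$, and $2-(\mu,\mu+2\rho)/2h$ with $\mu\neq0$. Since $\g$ is
simply-laced, every nonzero dominant $\mu$ in the root lattice satisfies $\mu\ge\theta$. So
$(\mu,\mu+2\rho)\ge(\theta,\theta+2\rho)=2h$, and all these eigenvalues are at most $1$.
\end{proof}

\subsection{Commuting Hamiltonians}

Let $\cC^{p,q}$ be the $\CC[[\lambda]]$-module of conserved charges of bidegree $(p,q)$ in the model
\eqref{model}. We can now prove the main result.

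\begin{theorem}\label{main}
Let $\g$ be simply-laced, let $k,\bar k$ be positive integers, and fix any renormalization scheme. For every
$s\ge1$ there are complex vector spaces $\cQ_s\subset\cC^{s,0}$ and $\cQ_{-s}\subset\cC^{0,s}$, each of
dimension $m_s$, such that:
\begin{itemize}
\item[(i)] setting $\lambda=0$ embeds $\cQ_s$ in $V_{s+1}/\partial V_s$, and $\cQ_{-s}$ in
$\bar V_{s+1}/\bar\partial\bar V_s$;
\item[(ii)] every $j\in\cQ_{\pm s}$ is $\g$-invariant and has no anomalous dimension, that is,
$\nabla j=sj$;
\item[(iii)] $[\cQ_s,\cQ_{s'}]=0$ for all nonzero integers $s,s'$.
\end{itemize}
\end{theorem}

\begin{proof}
We construct $\cQ_s$ for $s>0$. The other half follows by exchanging the chiralities.

\emph{Specialization.} In bidegree $(s,0)$, the differential on zero-forms is injective at $\eps=g=0$. So the
one-forms modulo exact forms make up a free $\cO$-module $\cE_s$ of finite rank. Over any $\cO$-algebra, the
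conserved charges of spin $s$ are the kernel of $d$ on $\cE_s$. Choosing $\cO$-linear representatives, we get
from $Q$ a bilinear map $\cE_s\times\cE_{s'}\to\cE_{s+s'}$ which computes the bracket. Thus conservation and
commutativity are equations with coefficients in $\cO$.

Let $\mathbb K$ be the algebraically closed field of Puiseux series in $\lambda$. By
Proposition~\ref{closure}, restriction to the isotropic line factors through a homomorphism
$\varphi(\cO)\to\mathbb K$. By Chevalley's extension theorem \cite[Theorem~5.21]{AM69}, this extends to a
valuation ring $\mathcal R$ of the field $K((t))$, with kernel the maximal ideal of $\mathcal R$.

Take the $K((t))$-span of the charges of spin $s$ in Proposition~\ref{aniso}, and intersect it with
$\cE_s\otimes\mathcal R$. Finitely generated torsion-free modules over a valuation ring are free, so this
intersection is a direct summand of rank $m_s$. Its image spans a subspace of
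$\cC^{s,0}\otimes\mathbb K$ of dimension $m_s$. As $s$ varies, these subspaces commute.

The module $\cC^{s,0}$ is free, and its fibre $\cC^{s,0}/\lambda\cC^{s,0}$ embeds in
$V_{s+1}/\partial V_s$, as in section~\ref{sec:lift}. We repeat the last step with the valuation ring of
$\mathbb K$, whose residue field is $\CC$. This gives commuting subspaces $\cQ_s^0$ of these fibres, of
dimension $m_s$.

\emph{Return to power series.} On $V\otimes\vac$, the term of $\gamma$ linear in $g\in\g\otimes\g$ vanishes,
by equivariance under the right-moving copy of $\g$. So $\gamma=O(\lambda^2)$ there. Let $j$ be a closed form
of spin $s$. The $dx$-component of the closed form $(\nabla-s)j$ is then divisible by $\lambda^2$. So is its
$d\bar x$-component, because $P$ is injective modulo $\lambda$ in bidegree $(s,1)$.

Since $\beta(\lambda)$ is $\lambda^2$ times a unit, $\beta(\lambda)^{-1}(s-\nabla)$ is a connection on
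$\cC^{s,0}$ with no pole at $\lambda=0$. Each element of the fibre therefore has a unique lift with
$\nabla j=sj$. Let $\cQ_s$ consist of the lifts of $\cQ_s^0$. By \eqref{leibniz}, the bracket of two such lifts
is the lift of the bracket of their values at $\lambda=0$, which is zero.

\emph{The remaining claims.} The bracket of charges of spins $s$ and $-s'$, with $s,s'>0$, lies in
$\cC^{s,s'}$. This module is zero, by \eqref{kunneth} and Nakayama's lemma.

Finally, consider the conserved charges of spin $s$ in all of $V\otimes\bar V$, and write
$\Omega=I^a\otimes I_a$. If such a charge has leading term $W$, conservation at first order says that each
$W_{(0)}I^a$ is a translate. By skew-symmetry, so is each $I^a_{(0)}W$. Thus $\g$ acts trivially on the fibre at
$\lambda=0$. By Nakayama's lemma, the nontrivial isotypic components of the module vanish.
\end{proof}

\begin{remark*}
For $2n$ massless Majorana fermions, with $n\geq3$, the Gross--Neveu interaction $(\bar\psi\psi)^2$ is a
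multiple of $J^a\bar J_a$ for $\g=\mathfrak{so}_{2n}$ at levels $k=\bar k=1$. The theorem gives a charge of every
odd spin, and one more for each $s\equiv n-1$ modulo $2n-2$. The non-abelian interaction of the chiral $SU(n)$
Gross--Neveu model with $k$ flavours is the case $\g=\mathfrak{sl}_n$, $\bar k=k$. There we get a charge of every
spin not divisible by $n$.
\end{remark*}

The existence of the currents extends to the universal vacuum modules used in \cite{FY22,LM26}.

\begin{corollary}
Replace $V$ and $\bar V$ by vacuum Verma modules at arbitrary levels $k,\bar k\in\CC$. Then the model
\eqref{model} has at least $m_s$ independent conserved charges of spin $s$, and as many of spin $-s$, to all
orders in $\lambda$.
\end{corollary}

\begin{proof}
At $\eps=0$, section~\ref{sec:pert} applies to these modules without change. In a Poincar\'e--Birkhoff--Witt
basis, the matrices of $d$ in bidegree $(s,0)$ have entries in $\CC[k,\bar k][[\lambda]]$, and $d$ is always
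injective on zero-forms. So the claim is the vanishing of certain minors of $d$ on one-forms. For integers
$k,\bar k>s$, the Verma modules agree with their simple quotients in the weights concerned, and the minors vanish
by Theorem~\ref{main}. These pairs of levels are Zariski dense, so the minors vanish identically.
\end{proof}

\appendix
\section{Computation of $S_{(1)}S$}\label{app}

\paragraph{A root count.}
Fix a root $\alpha$ and put $\ell=\ell(\alpha)$, $z=t^h$. There are $2h-4$ ordered pairs of roots with
$\alpha'+\alpha''=\alpha$. For each of them, $\ell(\alpha')+\ell(\alpha'')$ is $\ell$ or $\ell+h$. Let $n_0$ count
the pairs of the first kind. Since $\ell(\alpha')$ equals $(\rho,\alpha')$ for positive roots and
$(\rho,\alpha')+h$ for negative ones, we have $\sum_{\alpha'}(\alpha',\alpha)\ell(\alpha')=0$. Pairing $\alpha'$ with
$-\alpha'$, the same sum equals
\[
 2(2\ell-h)+\sum_{\alpha'+\alpha''=\alpha}\bigl(\ell(\alpha')+\ell(\alpha'')-h\bigr)=h(2\ell-2-n_0).
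\]
So $n_0=2\ell-2$, and
\begin{equation}\label{count}
 \frac12\sum_{\alpha'+\alpha''=\alpha}t^{\ell(\alpha')+\ell(\alpha'')}
 =t^\ell\bigl((\ell-1)+(h-1-\ell)z\bigr).
\end{equation}

\paragraph{The vectors $u$ and $v$.}
The matrix
\[
 k(\mathbf 1-\mathsf p\mathsf p\tp)=\begin{pmatrix}k-1&\sqrt k\\ \sqrt k&0\end{pmatrix}
\]
has trace $k-1$ and determinant $-k$. As $\mathsf p\cdot\mathsf p\ne0$, we can choose a unit vector $u$ obeying the
first condition of \eqref{uv}. Put $U=\nu\,uu\tp$ and $U'=k(\mathbf 1-\mathsf p\mathsf p\tp)-U$. Then
$\det U'=0$ and $\operatorname{tr}U'=\nu'\neq0$, so $U'=\nu'vv\tp$ for a unit vector $v$. One finds
$\mathsf p\tp U'\mathsf p=\nu'/k-1$, which is the second condition. The Cayley--Hamilton identity for $U+U'$ gives
\begin{equation}\label{CH}
 UU'+U'U=\nu U'+\nu'U+k\mathbf 1 .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{riccati}]
Write $A\circ B=\frac12A_{(1)}B$. On the states below this product is symmetric. We have
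$\omega_{\rm pf}\circ\omega_{\rm pf}=\omega_{\rm pf}$, $\omega_{\rm pf}\circ\omega_M=0$ and
$\omega_M\circ\omega_M=\omega_{M^2}$. Moreover
\[
 \omega_{\rm pf}\circ X_\alpha=\tfrac12\bigl(1-\tfrac1k\bigr)X_\alpha,\qquad
 \omega_M\circ X_\alpha=\tfrac12(\mathsf p\tp M\mathsf p)X_\alpha,\qquad
 X_\alpha\circ X_{\alpha'}=-\tfrac12X_{\alpha+\alpha'} .
\]
The last formula is for $\alpha'\ne-\alpha$, and its right-hand side is zero if $\alpha+\alpha'$ is not a root. For
opposite roots,
\[
 2X_\alpha\circ X_{-\alpha}=(e_\alpha)_{(-1)}e_{-\alpha}\otimes\vac
 +k\,\vac\otimes(e_{-\alpha})_{(-1)}e_\alpha-\alpha\otimes\alpha .
\]
By the Sugawara formula, this sums to
$\sum_\alpha X_\alpha\circ X_{-\alpha}=(k+h)\omega_{\rm pf}+hk\,\omega_{\mathsf p\mathsf p\tp}$.

Now $S=(\nu+\nu'z)\omega_{\rm pf}+\omega_M+\sum_\alpha t^{\ell(\alpha)}X_\alpha$, with $M=U+zU'$. By \eqref{uv} and
\eqref{count}, the components of \eqref{riccatieq} along $\omega_{\rm pf}$, along $t^\ell X_\alpha$ and along the
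Heisenberg states read
\begin{align*}
 (\nu+\nu'z)^2+(k+h)z&=\mathsf a+\mathsf b(\nu+\nu'z)-(1-z)hz\nu',\\
 (\nu-1)+(\nu'-1)z-(\ell-1)-(h-1-\ell)z&=\mathsf b-(1-z)\ell,\\
 M^2+hkz\,\mathsf p\mathsf p\tp&=\mathsf a\mathbf 1+\mathsf bM-(1-z)hzU' .
\end{align*}
The first follows from $\nu+\nu'=k-1$, and the second is immediate. In the third, the coefficients of $z^0$ and $z^2$
are $U^2=\nu U$ and $U'^2=\nu'U'$, and the coefficient of $z$ is \eqref{CH}.

Finally, let $\omega_V$ and $\omega_{V'}$ be the Sugawara vectors of the two factors. By \eqref{uv},
$S(1)=(k-1)\omega_V+\Omega$. Since
$(k+1+h)\omega_d=(k+h)\omega_V+(1+h)\omega_{V'}+\Omega$, we get
$S(1)=(k+1+h)\omega_d-(h+1)\omega=k\omega_d-(h+1)\omega_c$.
\end{proof}

\begin{thebibliography}{ZBLLW26}\small
\bibitem[ABL90]{ABL90} C.~Ahn, D.~Bernard, A.~LeClair, Fractional supersymmetries in perturbed coset CFTs and
integrable soliton theory, Nucl. Phys. B346 (1990) 409.
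\bibitem[AGG80]{AGG80} D.~Amit, Y.~Goldschmidt, G.~Grinstein, Renormalisation group analysis of the phase transition in
the 2D Coulomb gas, sine-Gordon theory and XY-model, J. Phys. A13 (1980) 585.
\bibitem[AL79]{AL79} N.~Andrei, J.~Lowenstein, Diagonalization of the chiral-invariant Gross--Neveu Hamiltonian,
Phys. Rev. Lett. 43 (1979) 1698.
\bibitem[AM69]{AM69} M.~Atiyah, I.~Macdonald, \emph{Introduction to Commutative Algebra}, Addison-Wesley, 1969.
\bibitem[Ber91]{Ber91} D.~Bernard, Hidden Yangians in 2D massive current algebras, Commun. Math. Phys. 137 (1991) 191.
\bibitem[BL91]{BL91} D.~Bernard, A.~LeClair, Quantum group symmetries and non-local currents in 2D QFT,
Commun. Math. Phys. 142 (1991) 99.
\bibitem[DF73]{DF73} R.~Dashen, Y.~Frishman, Thirring model with $U(n)$ symmetry: scale invariant only for fixed values of
a coupling constant, Phys. Lett. B46 (1973) 439.
\bibitem[DLMV19]{DLMV19} F.~Delduc, S.~Lacroix, M.~Magro, B.~Vicedo, Assembling integrable $\sigma$-models as affine Gaudin
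models, arXiv:1903.00368.
\bibitem[EG73]{EG73} H.~Epstein, V.~Glaser, The role of locality in perturbation theory, Ann. Inst. H. Poincar\'e A19
(1973) 211.
\bibitem[EHMM99]{EHMM99} J.~Evans, M.~Hassan, N.~MacKay, A.~Mountain, Local conserved charges in principal chiral models,
arXiv:hep-th/9902008.
\bibitem[FF96]{FF96} B.~Feigin, E.~Frenkel, Integrals of motion and quantum groups, Lect. Notes Math. 1620 (1996) 349,
arXiv:hep-th/9310022.
\bibitem[FF07]{FF07} B.~Feigin, E.~Frenkel, Quantization of soliton systems and Langlands duality, arXiv:0705.2486.
\bibitem[FY22]{FY22} T.~Franzini, C.~Young, Quartic Hamiltonians, and higher Hamiltonians at next-to-leading order, for the
affine $\mathfrak{sl}_2$ Gaudin model, arXiv:2205.15815.
\bibitem[GN74]{GN74} D.~Gross, A.~Neveu, Dynamical symmetry breaking in asymptotically free field theories,
Phys. Rev. D10 (1974) 3235.
\bibitem[GW80]{GW80} Y.~Goldschmidt, E.~Witten, Conservation laws in some two-dimensional models, Phys. Lett. B91 (1980) 392.
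\bibitem[HK89]{HK89} M.~Halpern, E.~Kiritsis, General Virasoro construction on affine $g$, Mod. Phys. Lett. A4 (1989) 1373.
\bibitem[KL21]{KL21} G.~Kotousov, S.~Lukyanov, ODE/IQFT correspondence for the generalized affine $\mathfrak{sl}(2)$ Gaudin
model, arXiv:2106.01238.
\bibitem[KLT22]{KLT22} G.~Kotousov, S.~Lacroix, J.~Teschner, Integrable sigma models at RG fixed points: quantisation as affine
Gaudin models, arXiv:2204.06554.
\bibitem[LM26]{LM26} S.~Lacroix, A.~Molines, On the integrable structure of the $SU(2)$ Wess--Zumino--Novikov--Witten model,
arXiv:2601.20960.
\bibitem[LS78]{LS78} J.~Lowenstein, E.~Speer, Existence of conserved currents in the perturbative sine-Gordon and massive
Thirring models, Commun. Math. Phys. 63 (1978) 97.
\bibitem[LS79]{LS79} J.~Lowenstein, E.~Speer, Conservation of local currents in the quantum chiral model, Nucl. Phys. B158
(1979) 397.
\bibitem[LVY18a]{LVY18a} S.~Lacroix, B.~Vicedo, C.~Young, Affine Gaudin models and hypergeometric functions on affine opers,
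arXiv:1804.01480.
\bibitem[LVY18b]{LVY18b} S.~Lacroix, B.~Vicedo, C.~Young, Cubic hypergeometric integrals of motion in affine Gaudin models,
arXiv:1804.06751.
\bibitem[Mor23]{Mor23} Y.~Moriwaki, Two-dimensional conformal field theory, full vertex algebra and current-current
deformation, Adv. Math. 427 (2023).
\bibitem[Nik09]{Nik09} N.~Nikolov, Anomalies in quantum field theory and cohomologies of configuration spaces, arXiv:0903.0187.
\bibitem[NST14]{NST14} N.~Nikolov, R.~Stora, I.~Todorov, Renormalization of massless Feynman amplitudes in configuration space,
Rev. Math. Phys. 26 (2014), arXiv:1307.6854.
\bibitem[Sfe14]{Sfe14} K.~Sfetsos, Integrable interpolations: from exact CFTs to non-Abelian T-duals, Nucl. Phys. B880 (2014) 225.
\bibitem[Vic17]{Vic17} B.~Vicedo, On integrable field theories as dihedral affine Gaudin models, arXiv:1701.04856.
\bibitem[Wit78]{Wit78} E.~Witten, Some properties of the $(\bar\psi\psi)^2$ model in two dimensions, Nucl. Phys. B142 (1978) 285.
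\bibitem[Zam89]{Zam89} A.~Zamolodchikov, Integrable field theory from conformal field theory, Adv. Stud. Pure Math. 19 (1989) 641.
\bibitem[ZBLLW26]{ZBLLW26} Z.~Zhou, C.~Bai, Y.~Li, B.~Lian, X.~Wang, Integrable Halperin fractional quantum Hall edges beyond
free theory, arXiv:2612.02398.
\end{thebibliography}

\end{document}
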